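\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gh}{\mathfrak h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bD}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\gH^{\rm out}}
\newcommand{\Or}{O(r^{-\infty})}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Asymptotic completeness for $\exp(\phi)_2$]{Asymptotic completeness for the $\exp(\phi)_2$ quantum field theory}
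\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove asymptotic completeness, at all energies and all couplings, for the massive scalar field with an even exponential interaction in two space-time dimensions, without any cutoff. Every state is a superposition of scattering states of stable particles, and the scattering matrix is unitary. The proof embeds the interacting Hilbert space into the Fock space of a white noise, where states can be localized geometrically, as in many-body problems. A RAGE theorem then produces the particles, and Lorentz invariance supplies the convexity needed to follow them for all times.
\end{abstract}

\maketitle

\section{Introduction and main result}

The RAGE theorem \cite{Rue69,AG73,Enss78} identifies the quantum states that remain localized for long times with the bound states of the Hamiltonian. Lampart and Lewin \cite{LL15} found its many-body form: in the geometric topology of \cite{Lew11}, the ergodic means of an $N$-body state accumulate only at mixtures of bound states of subsystems. This is a weak version of the principle that every state eventually breaks up into stable fragments which move freely. The strong version, asymptotic completeness, is a theorem for $N$-body Schr\"odinger operators whose pair potentials decay fast enough \cite{SS87,Graf90,Der93,Yaf93}.

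In relativistic quantum field theory the same principle underlies the interpretation in terms of particles, and proving it is an old problem \cite{HS65,JW06}. Haag and Ruelle \cite{Haag58,Rue62} constructed scattering states, but their theory does not say that these span the Hilbert space. For weakly coupled $P(\phi)_2$ models this is known in the two-particle and three-particle regions \cite{SZ76,CD82}. It is known at all energies for integrable models, in which no particles are produced \cite{Lec08}. It is also known for models which are not relativistic, either because the interaction is confined to a fixed region \cite{DG00,DGK15} or because they are Galilei covariant \cite{Der98}. Dybalski and G\'erard \cite{DyG14} gave a general criterion in terms of particle detectors. We know of no massive, local, relativistic and non-integrable model for which completeness has been established at all energies.

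There are two obstacles. The interacting vacuum is not a Fock vacuum, so there is no obvious way of cutting a state into pieces, as is done in \cite{Lew11,LL15}. Moreover, the convexity argument of $N$-body scattering theory \cite{Graf90} relies on quadratic kinetic energies. In this paper we overcome both for one of the classical models of constructive field theory, the exponential interaction of Albeverio and H{\o}egh-Krohn.

\subsection*{The model}
Let $m>0$, let $\nu$ be a finite positive measure with compact support in $(-\sqrt{4\pi},\sqrt{4\pi})$, and set $V(\phi)=\int\cosh(\alpha\phi)\,d\nu(\alpha)$. Let $\mu_0$ be the Gaussian measure with covariance $(-\Delta+m^2)^{-1}$ on $\R^2$. The limit
\begin{equation}\label{eq:mu}
d\mu=\lim_{\Lambda\nearrow\R^2}Z_\Lambda^{-1}\exp\Big(-\int_\Lambda{:}V(\phi){:}\Big)\,d\mu_0
\end{equation}
exists, is Euclidean invariant, and is the Euclidean version of a Wightman field theory \cite{AHK74,Sim74,FP77}. We denote the points of $\R^2$ by $(s,x)$, reserve $t$ for the real time, and write $\phi_s(h)=\int\phi(s,x)h(x)\,dx$.

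The measure $\mu$ has the Markov property for half-planes (see \cite{Gie83,Zeg84}; we recover this below). The physical Hilbert space $\gH$ is therefore the space of square-integrable functions of the time-zero field $\phi_0$, and the vacuum is $\Omega=1$. The joint spectrum of the energy $H$ and the momentum $P$ is a Lorentz invariant subset of the forward cone. On $\Omega^\perp$ we have $H\geq m$, hence the mass $M=\sqrt{H^2-P^2}$ is at least $m$ there. We will see that vectors of bounded energy belong to $L^p(\mu)$ for all $p<\infty$, so that they can be multiplied.

\subsection*{Main result}
The \emph{one-particle space} $\gh$ is the closed span of the eigenvectors of $M$ in $\Omega^\perp$. It contains all the stable particles, including bound states and those whose mass may be embedded in the continuum. We call $\psi_1,\dots,\psi_n\in\gh$ \emph{admissible} if they are eigenvectors of $M$ of bounded energy, and if their spectral measures for the velocity $P/H$ have pairwise disjoint supports.

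\begin{theorem}[Asymptotic completeness]\label{thm:AC}
For admissible $\psi_1,\dots,\psi_n$, the limits
\begin{equation}\label{eq:HR}
(\psi_1\times\cdots\times\psi_n)_\pm=\lim_{t\to\pm\infty}e^{itH}\prod_{j=1}^n\big(e^{-itH}\psi_j\big)
\end{equation}
exist in $\gH$. The maps
$$\Omega_\pm:\ a^*(\psi_1)\cdots a^*(\psi_n)|0\rangle\mapsto(\psi_1\times\cdots\times\psi_n)_\pm$$
extend to unitary operators from the symmetric Fock space over $\gh$ \emph{onto} $\gH$. They intertwine the second quantizations of $H|_\gh$ and $P|_\gh$ with $H$ and $P$.
\end{theorem}

The vectors \eqref{eq:HR} are the Haag--Ruelle states, written in the representation in which $\phi_0$ is diagonal; see Remark~\ref{rem:HR}. No assumption is made on the mass spectrum. In particular, the existence of particles is part of the conclusion.

\begin{corollary}\label{cor}
The scattering matrix $\Omega_+^*\Omega_-$ is unitary, and $M$ has no singular continuous spectrum. If $m_*\geq m$ is the bottom of the spectrum of $M$ on $\Omega^\perp$, then the spectrum of $M$ in $[m_*,2m_*)$ consists of isolated eigenvalues.
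\end{corollary}

We do not determine the number of particle species. We also emphasize that the theorem does not cover the $P(\phi)_2$ models, because Wick ordering destroys the convexity of a polynomial. Convexity is used only to prove the next proposition.

\subsection*{Geometric localization in the interacting vacuum}
Let $W$ be a white noise on $\R^2$ and $W_-$ its restriction to $s<0$. The chaos expansion identifies $\cF:=L^2(\sigma(W_-))$ with the Fock space over $L^2(\R_-\times\R)$, and the Malliavin derivative $D$ with the annihilation operator. To avoid confusion with the physical particles, we call the particles of $\cF$ \emph{points}, and we denote their number by $\cN$.

A \emph{cylinder function} has the form $f(\phi_0(h_1),\dots,\phi_0(h_k))$ with $f\in C_b^\infty$ and $h_i\in C_c^\infty(\R)$. Its gradient is $\nabla f=\sum_i(\partial_if)h_i\in L^2(\R)$. Finally, $p_s$ is the positive convolution kernel of $e^{-s\sqrt{m^2-\partial_x^2}}$.

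\begin{proposition}[White noise representation]\label{prop:noise}
The field $\phi$ can be realized as a function of $W$, with the following properties.
\begin{enumerate}
\item $\phi_0$ is a function of $W_-$, and $\bE[\psi(\phi_s)|W_-]=e^{-sH}\psi$ for $s\geq0$ and $\psi\in\gH$.
\item For $h\in C_c^\infty(\R)$, the vector $b_h:=H\phi_0(h)$ satisfies $\|b_h\|\leq C\|h\|_{H^1}$, and
\begin{equation}\label{eq:SDE}
W(1_{[s,s']}\otimes h)=\phi_{s'}(h)-\phi_s(h)+\int_s^{s'}b_h(\phi_r)\,dr .
\end{equation}
\item The cylinder functions are a form core for $H$, and $\langle\psi,H\psi\rangle=\frac12\bE\|\nabla\psi\|^2$.
\item For $\psi$ in the form domain of $H$ we have, almost surely,
\begin{equation}\label{eq:D}
|D_{s,y}\psi|\leq(p_{|s|}*|\nabla\psi|)(y),\qquad\|D\psi\|_{H^{1/4}(\R^2)}\leq C\|\nabla\psi\|_{L^2(\R)}.
\end{equation}
\end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{app:noise}. Thus $\gH$ is a subspace of $\cF$, and we denote by $\Pi$ the orthogonal projection onto it. By \eqref{eq:SDE}, translating $\phi$ amounts to translating $W$. By \eqref{eq:D},
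\begin{equation}\label{eq:NH}
\langle\psi,\cN\psi\rangle=\bE\|D\psi\|^2\leq m^{-1}\langle\psi,H\psi\rangle .
\end{equation}
Together with the Gaussian logarithmic Sobolev inequality and Gross' theorem \cite{Gro75}, this shows that $e^{-sH}$ is bounded from $L^2$ to $L^p$ for $s$ large enough, depending on $p<\infty$.

For $I\subset\R$, let $\pi_I$ be the projection onto the configurations that have no point with position $x\in I$, and let $q_I=1-\pi_I$. Equivalently, $\pi_I$ integrates out the noise over $I$. More generally, if $K$ is an orthogonal projection on $L^2(\R_-\times\R)$, then $\Gamma(K)$ is a conditional expectation, and
\begin{equation}\label{eq:Poinc}
\|G-\Gamma(K)G\|^2\leq\bE\|(1-K)DG\|^2 .
\end{equation}
Since $\cN$ has compact resolvent when there are finitely many modes, we obtain a compactness criterion, as in \cite{DMN92,Lew11}: \emph{a set on which $\|G\|^2+\bE\|DG\|^2$ is bounded is precompact in $\cF$ if the right side of \eqref{eq:Poinc} can be made uniformly small with $K$ of finite rank.}

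For $f\in L^\infty(\R)$ we define the local energy as the quadratic form
$$\langle\psi,\cE(f)\psi\rangle=\frac12\,\bE\int f(x)|\nabla_x\psi|^2\,dx .$$
Let $\hat f$ be the multiplication, in $\cF$, by the value of $f$ at the position of the point with the largest $s$, and set $\hat f\Omega=0$. This operator multiplies the integrand of the It\^o representation by $f$. By It\^o's formula and \eqref{eq:SDE}, the integrand of $\psi\in\gH$ at time $s<0$ is $(\nabla e^{sH}\psi)(\phi_s)$. Hence $\Pi\hat f\,\Pi=2\int_0^\infty e^{-sH}\cE(f)e^{-sH}ds$. Between vectors of bounded energy, this gives
\begin{equation}\label{eq:Ef}
\cE(f)=\tfrac12\big(H\Pi\hat f\,\Pi+\Pi\hat f\,\Pi H\big).
\end{equation}

\subsection*{Strategy of the proof}
We take two independent copies of the field and exchange their noises to the right of a position $a$. This is a version of the geometric localization of \cite{DG00,Lew11}, and of the local flip of \cite{DL83}. We show that it almost commutes with the dynamics when there are no points near $a$ (Step~1). This yields local conservation laws, and Lorentz invariance identifies the current of the energy with the momentum (Step~2). The energy distribution can then play the role of the mass distribution in Graf's argument. Combined with ideas of Deift--Simon \cite{DS77} and Yafaev \cite{Yaf93}, this gives asymptotic clustering (Step~3) and the scattering states (Step~4). A RAGE theorem leads to a Mourre estimate, by an induction modelled on \cite{FH82} (Step~5). We conclude by induction on the energy (Step~6).

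The description of $H$ and of the boost as Dirichlet forms goes back to \cite{Ara60,AHK77}. Formula \eqref{eq:refl} below is the forward-backward martingale decomposition of \cite{LZ88}.

\section{Proof of Theorem~\ref{thm:AC}}

We write $\psi_t=e^{-itH}\psi$. Since complex conjugation reverses time, we only consider $t\to+\infty$.

We often use $n$ independent copies of the field, on $\gH^{\otimes n}\subset\cF^{\otimes n}$. The symbols $H,P,\Pi,\cN,\pi_I$ then refer to all the copies together. Restricting to vectors $G\otimes\Omega$ gives back the operators for fewer copies; we refer to this as \emph{adding vacuum copies}.

For a real $\chi\in C_c^\infty(\R)$ we abbreviate $\chi(H)\Pi$ to $\chi$, and call this operator a \emph{cutoff}. By \eqref{eq:NH}, $\cN^{1/2}\chi$ is bounded. We set $\pi_{a,r}=\pi_{[a-r,a+r]}$ and $q_{a,r}=1-\pi_{a,r}$, and note that
\begin{equation}\label{eq:qN}
\int_\R q_{a,r}\,da\leq2r\,\cN .
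\end{equation}
The symbol $\Or$ denotes a quantity bounded by $C_kr^{-k}$ for all $k$ and all $r\geq1$. The constants may depend on the cutoffs and on the number of copies, but not on positions. We write
$$A\approx_aB\qquad\text{if}\qquad\|(A-B)\pi_{a,r}\|=\Or .$$

\subsection*{Step 1. Cutting a state}
Choose two of the copies, and let $S_a$ exchange their noises in the half-plane $x>a$. This is a self-adjoint unitary operator which commutes with $\cN$ and with every $\pi_I$. For an interval $I$ we similarly denote by $S_I$ the exchange over $I$, and by $I_r$ the $r$-neighborhood of $I$. For two copies, projecting the second on the vacuum gives
\begin{equation}\label{eq:glue}
\langle\Omega|_2\,S_a(G\otimes G')=\big(\pi_{(a,\infty)}G\big)\big(\pi_{(-\infty,a)}G'\big).
\end{equation}

\begin{lemma}\label{lem:cut}
For every cutoff $\chi$ we have $S_a\chi\approx_a\chi S_a$. Moreover, $\|q_I\chi\pi_{I_r}\|=\Or$ for every interval $I$, bounded or not.
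\end{lemma}

\begin{proof}
Write $S=S_a$ and $\pi=\pi_{a,r}$. Choose $s_0$ such that $B=e^{-s_0H}\Pi$ is bounded from $L^2$ to $L^4$. We claim that
\begin{equation}\label{eq:Bj}
\|(B^j-SB^jS)\pi\|\leq Ce^{-cr}\qquad\text{for all }j\geq1 .
\end{equation}
The cutoff is a smooth function of $B$ which vanishes near $0$. On $[0,1]$, this function is within $O(d^{-\infty})$ of a polynomial of degree $d$ without constant term, whose coefficients are at most $C^d$. Taking for $d$ a small multiple of $r$, we see that \eqref{eq:Bj} implies the first statement.

Let $\|G\|=1$ and $Z=\pi(B^j-SB^jS)G$. By Proposition~\ref{prop:noise}(1), $B^j$ is $\Pi$ followed by a time shift and by $\bE[\,\cdot\,|W_-]$. The last two operations are contractions which commute with $S$. Therefore
\begin{equation}\label{eq:Z}
\|Z\|^2=\langle(B^j-SB^jS)Z,G\rangle\leq\|(\Pi-S\Pi S)Z\| .
\end{equation}

We first regularize $Z$. We have $Z=\pi(\psi-S\psi')$, where $\psi=B^jG$ and $\psi'=B^jSG$ are bounded in $L^4$ and in the form norm. Let $0<\kappa<1$. We truncate $\psi$ and $\psi'$ at modulus $\kappa^{-1}$, and then apply $e^{-\kappa^2\cN}$. This changes them by $O(\kappa)$ in $L^2$. By Mehler's formula, the results satisfy $\|D\,\cdot\,\|\leq\kappa^{-2}$ almost surely.

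Next we condition on finitely many variables $|R|^{-1/2}W(R)$. Here the $R=[-s_{i+1},-s_i]\times J$ are disjoint rectangles, with $s_i=i\kappa^4\leq r$ and with intervals $J$ outside $[a-r,a+r]$. If the $J$ are short and numerous enough, then \eqref{eq:D} and \eqref{eq:Poinc} show that this changes $Z$ by $O(\kappa+e^{-mr})$. Altogether, we obtain a function $Z'$ of these variables, with Lipschitz constant $2\kappa^{-2}$, such that $\|Z-Z'\|\leq C(\kappa+e^{-mr})$.

We now compute $\Pi Z'$. Let $W^*$ be the white noise associated by \eqref{eq:SDE} with the reflected field $\phi_{-s}$. For $0\leq s<s'$,
\begin{equation}\label{eq:refl}
W^*(1_{[-s',-s]}\otimes h)=W(1_{[s,s']}\otimes h)-2\big(\phi_{s'}(h)-\phi_s(h)\big).
\end{equation}
The variable $Z'(W^*)$ is a function of $(\phi_s)_{s\geq0}$. By the Markov property and reflection invariance,
$$\Pi Z'=\bE[Z'(W^*)|W_-],\qquad S\Pi SZ'=\bE\big[Z'\big(S((SW)^*)\big)\big|W_-\big],$$
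where $S$ acts on the noise at all times.

Let us compare the two arguments of $Z'$ on a rectangle $R$. The first terms on the right of \eqref{eq:refl} coincide. The second terms are $\phi(1_J)$ and $\phi'(1_J)$, where $\phi'$ is built from a noise that equals $W$ on the side of $a$ containing $J$, and is independent of $W$ on the other side. Put $h_J=|J|^{-1/2}1_J$. By \eqref{eq:Poinc}, \eqref{eq:D} and Bessel's inequality, we have for every $s$
$$\sum_J\bE|\phi_s(h_J)-\phi'_s(h_J)|^2\leq4\int_0^\infty\!\!\int_{x<-r}\int_{y>0}p_u(x-y)^2\,dy\,dx\,du\leq Ce^{-2c_1r}$$
with $c_1>0$. There are at most $1+r\kappa^{-4}$ times $s_i$, and the normalization of the variables contributes a factor $\kappa^{-2}$. Hence
$$\|(\Pi-S\Pi S)Z'\|\leq C\kappa^{-6}r^{1/2}e^{-c_1r}.$$
Choosing $\kappa=e^{-c_1r/7}$ and inserting in \eqref{eq:Z} proves \eqref{eq:Bj}.

Since the exchanges commute with the projections $\pi$, the first statement extends to products of exchanges, on states with no points near any of the cuts. For the second statement, add a vacuum copy to each copy and exchange the two over $I$. This fixes $\pi_{I_r}G\otimes\Omega$. It therefore fixes $\chi\pi_{I_r}G\otimes\Omega$ up to $\Or$, and it remains to project the new copies on the vacuum.
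\end{proof}

The second statement says that cutoffs preserve gaps in the configuration of points. This allows us to multiply relations $\approx_a$. To integrate them we use the following lemma, in which
$$\rho_a(G)^2:=\sum_{i\geq0}4^{-i}\|q_{a,2^i}G\|^2 .$$

\begin{lemma}\label{lem:sum}
If $\|A\|\leq C$, $A\approx_a0$ and $A^*\approx_a0$, then
$$|\langle G',AG\rangle|\leq C'\|A\|^{1/2}\rho_a(G')\rho_a(G).$$
Moreover $\int\rho_a(G)^2da\leq4\|\cN^{1/2}G\|^2$. If the $a_j$ are at mutual distance at least $1$, then $\sum_j\rho_{a_j}(G)^2\leq6\|\cN^{1/2}G\|^2$.
\end{lemma}

\begin{proof}
Let $Q_0=q_{a,1}$ and $Q_i=q_{a,2^i}-q_{a,2^{i-1}}$. These projections add up to $1-|\Omega\rangle\langle\Omega|$, and $A\Omega=A^*\Omega=0$. We have
$$\|Q_iAQ_l\|\leq\min\big(\|A\|,C2^{-8\max(i,l)}\big)\leq C\|A\|^{1/2}4^{-i-l}.$$
The first claim follows by the Cauchy--Schwarz inequality. The others follow from \eqref{eq:qN} and from $\sum_jq_{a_j,r}\leq(2r+1)\cN$.
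\end{proof}

\subsection*{Step 2. Conservation laws}
We consider symmetric forms $O(f)$, defined for real $f\in L^\infty(\R)$ on the vectors of bounded energy. We assume that $O(f)\Omega=0$ and that $\langle\psi',O(f)\psi\rangle=\int f\,o_{\psi',\psi}$, where $\|o_{\psi',\psi}\|_{L^1}\leq C_E\|\psi'\|\|\psi\|$ for energies at most $E$. For $n$ copies and weights $f=(f_1,\dots,f_n)$ we set $O(f)=\sum_lO_l(f_l)$, where $O_l$ acts on the $l$th copy. We denote by $f^a$ the weights obtained by exchanging those of the two chosen copies on $x>a$.

\begin{definition}
$O$ is a \emph{local observable} if, for all $n$ and all cutoffs,
$$S_a\,\chi O(f)\chi\approx_a\chi O(f^a)\chi\,S_a$$
uniformly for $\|f\|_\infty\leq1$.
\end{definition}

If $O$ is local, the argument at the end of the proof of Lemma~\ref{lem:cut} shows that $\chi O(f)\chi$ preserves gaps. It also gives, for every interval $I$,
\begin{equation}\label{eq:supp}
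\|\chi O(f)\chi\,\pi_{I_r}\|=\Or\qquad\text{if }\supp f\subset I,
\end{equation}
because the exchange over $I$ makes $O(f)$ act on vacuum copies.

The energy $\cE$ is local. This follows from \eqref{eq:Ef} and Lemma~\ref{lem:cut}, since $\hat f$ commutes with the $\pi_I$ and $S_a\hat f=\widehat{f^a}S_a$.

\begin{lemma}[Currents]\label{lem:current}
Let $O$ be local and assume that $O(1)$ commutes with $H$. Put $\dot O(a)=i[H,O(1_{>a})]$. Then $O'(f):=\int f(a)\dot O(a)\,da$ is a local observable, and $i[H,O(f)]=O'(f')$ whenever $f'\in L^1\cap L^\infty$.
\end{lemma}

\begin{proof}
Consider $O_l(1_{>a})$, add a vacuum copy $l'$, and give it the weight $1_{<a}$. The exchange of $l$ and $l'$ at $a$ turns this observable into $O_{l'}(1)$, which commutes with $H$. Next to a cutoff, $H$ may be replaced by a cutoff. Lemma~\ref{lem:cut} therefore gives
\begin{equation}\label{eq:dotO}
\chi\dot O_l(a)\chi\approx_a0 .
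\end{equation}
By Lemma~\ref{lem:sum}, the matrix elements of $\dot O(a)$ are integrable, with the required bound. The formula for $i[H,O(f)]$ follows from $f=f(-\infty)+\int f'(a)1_{>a}\,da$.

It remains to prove that $O'$ is local. Let $l,l'$ be the exchanged copies. For $b>a$, the locality of $O$ gives $S_a\chi\dot O_l(b)\chi\approx_a\chi\dot O_{l'}(b)\chi S_a$. For $b<a$ it gives
$$S_a\chi\dot O_l(b)\chi\approx_a\chi\big(\dot O_l(b)-\dot O_l(a)+\dot O_{l'}(a)\big)\chi S_a\approx_a\chi\dot O_l(b)\chi S_a ,$$
by \eqref{eq:dotO}. The weights of the other copies are unaffected. Hence, if $A=S_a\chi O'(f)\chi-\chi O'(f^a)\chi S_a$, we have $A\pi_{a,r}=\int A_b\,db$ with $\|A_b\|=\Or$. By \eqref{eq:dotO}, $A_b\approx_b0$ and $A_b^*\approx_b0$. Lemma~\ref{lem:sum} shows that the compression of $A\pi_{a,r}$ to $\{\cN\leq r^k\}$ has norm $\Or$, for every $k$. Since $\cN^{1/2}A$ and $A\cN^{1/2}$ are bounded, the remainder is $O(r^{-k/2})$.
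\end{proof}

We denote the current of the energy by $\cP:=\cE'$. Rotation invariance of $\mu$ enters through the next lemma, which is proved in Appendix~\ref{app:boost}.

\begin{lemma}\label{lem:boost}
We have $\cP(1)=P$.
\end{lemma}

In particular $\cP(1)$ is conserved, and we may define the stress $\cT:=\cP'$. We now have three local observables, with
\begin{equation}\label{eq:cons}
i[H,\cE(f)]=\cP(f'),\qquad i[H,\cP(f)]=\cT(f').
\end{equation}
By translation covariance, $\cT(1)$ commutes with $P$.

\begin{lemma}\label{lem:comm}
Consider two copies, with the same weight on both. Let $A(a)$ be $\chi\cE(1_{>a})\chi$, $\chi\cP(1_{>a})\chi$ or a cutoff. Let $B(b)$ be an operator of the same kind, or $\chi S_b\chi$. Then $\|[A(a),B(b)]\pi_{a,r}\pi_{b,r}\|=\Or$.
\end{lemma}

\begin{proof}
Suppose first that $B(b)$ is of the same kind as $A(a)$. Add vacuum copies and use exchanges at $a$ and $b$ to move the three intervals delimited by $a,b$ to three different groups of copies. The weights on the vacuum copies can be chosen freely. We choose them so that, after the exchanges, all the weights are independent of $x$. The two operators then become functions of the commuting operators $H_l$ and $P_l$.

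For $B(b)=\chi S_b\chi$, we use that $S_b$ commutes with $A(a)$ and with $\chi$ in the sense of $\approx_b$, together with the first case for $A(a)$ and $\chi$.
\end{proof}

\subsection*{Step 3. Asymptotic clustering}
In this step there are two copies.

\begin{proposition}\label{prop:cluster}
Let $I$ be an open interval and let $\Xi\in\gH\otimes\gH$ have energy at most $E$.
\begin{enumerate}
\item There are finitely many $v_c\in I$ and $\Xi_c\in\gH\otimes\gH$, of energy at most $E$, such that $\Xi_t-\sum_cS_{v_ct}(\Xi_c)_t\to0$.
\item If $q_{It}\Xi_t\to0$ and $v\in I$, then there is $\Xi'\in\gH\otimes\gH$, of energy at most $E$, such that $S_{vt}\Xi_t-\Xi'_t\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix cutoffs $0\leq\chi_0,\chi\leq1$ with $\chi_0=1$ on $[0,E]$ and $\chi=1$ on $\supp\chi_0$. Let $E_1=\max\supp\chi$. We write $A\simeq B$ if $\|A-B\|=O(t^{-\eps})$ for some $\eps>0$, and we set $\bD=t(\partial_t+i[H,\cdot\,])$. For a smooth $g(v)$ which vanishes near $-\infty$ and is constant near $+\infty$, let $O[g]=\chi O(g(\cdot/t))\chi$. By \eqref{eq:cons},
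\begin{equation}\label{eq:DE}
\bD\cE[g]=\cP[g']-\cE[vg'],\qquad\bD\cP[g]=\cT[g']-\cP[vg'].
\end{equation}

\smallskip\noindent\emph{Functional calculus.}
We have $O[g]=\int g'(v)\chi O(1_{>vt})\chi\,dv$. By Lemma~\ref{lem:comm} and \eqref{eq:qN} with $r=t^{1/3}$, the operators $\cE[g]$, $\cP[g]$, the cutoffs, and any one operator $\int\beta(v)\chi S_{vt}\chi\,dv$ with $\beta\in C_c^\infty$ all commute up to $O(t^{-1/3})$.

Let $A=(A_1,\dots,A_d)$ be a family of such operators, and let $\mathcal Q$ be a box containing the product of their spectra. For a smooth $G$, multiplied by a fixed function in $C_c^\infty$ equal to $1$ near $\mathcal Q$, we set $G(A)=\int\widehat G(\xi)e^{i\xi\cdot A}d\xi$. The exponential differs from the ordered product of the $e^{i\xi_jA_j}$ by $O(|\xi|^2t^{-1/3})$. This gives the usual rules. We have $G_1(A)G_2(A)\simeq(G_1G_2)(A)$, and $G(A)\simeq0$ if $G$ vanishes near $\mathcal Q$. If the $\bD A_j$ are again operators of this type, then $\bD G(A)\simeq\sum_j\partial_jG(A)\,\bD A_j$. Finally, $G(A)\geq-Ct^{-\eps}$ if $G$ is nonnegative near $\mathcal Q$; this follows from the product rule applied to $\sqrt{G+t^{-\eps}}$ with $\eps$ small.

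\smallskip\noindent\emph{A region with little energy is empty.}
Let $J,J'$ be compact intervals with $J$ in the interior of $J'$. Assume that $g\geq0$, that $g\geq1$ on $J'$, and that $\theta\in C_c^\infty(-\infty,m)$. We claim that
\begin{equation}\label{eq:gap}
q_{Jt}\,\theta(\cE[g])\,\chi_0\simeq0 .
\end{equation}
By the functional calculus we may replace $\cE[g]$ by $A=\cE[g]+m(1-\chi^2)$. Add two vacuum copies with the weight $\max(g,1)$, and call $A'$ the corresponding operator for four copies. Let $Q$ project on the orthogonal complement of the vacuum of the new copies. Then $Q$ commutes with $A'$, and $A'Q\geq mQ$ because of the mass gap. Thus $Q\theta(A')=0$.

Choose $a$ and $b$ uniformly at random in the two components of $(J'\setminus J)t$, and let $\mathcal I\Xi=S_{[a,b]}(\Xi\otimes\Omega)$, where each copy is exchanged with a new one. The exchange does not alter the weights. By locality and \eqref{eq:qN}, the vector $(\mathcal IA-A'\mathcal I)\Xi$ is $O(t^{-1/3})\|\Xi\|$ in mean square, for all $\Xi$ of energy at most $E_1$. These vectors form an invariant subspace of $A$. By Duhamel's formula, the same bound holds with $\theta(A)$ and $\theta(A')$ in place of $A$ and $A'$. Since $Q\mathcal I=\mathcal Iq_{[a,b]}$ and $q_{Jt}\leq q_{[a,b]}$, we obtain \eqref{eq:gap}.

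\smallskip\noindent\emph{A convex function of the energy distribution.}
Fix an integer $c_0$ with $mc_0^2/32>c_0E_1+m$. For integers $|c|\leq c_0$ let $v_c=v_0+c\eta$. We choose $v_0\in I$ and $\eta>0$ such that all the intervals $J_c=[v_c-\eta/3,v_c+\eta/3]$ lie in $I$. Let $f_c$ be the convolution of $(v-v_c)_+$ with a fixed smooth probability density supported in $(-\eta/4,\eta/4)$. We define
$$X_c=\cE[f_c-f_0],\qquad\Phi_c=\cP[f_c']+\cE[f_c-vf_c'],\qquad Y_c=\int f_c''(v)\,\chi S_{vt}\chi\,dv ,$$
and $u_c=\Phi_c-X_c$. Then $\|X_c\|\leq|c|\eta E_1$ and $\|Y_c\|\leq1$. Using \eqref{eq:DE}, we find
\begin{align*}
\bD X_c&=u_c-\Phi_0,\\
\bD\Phi_c&=\cT[f_c'']-2\cP[vf_c'']+\cE[v^2f_c''],\\
\bD Y_c&=\int f_c''(a/t)\,i[H,\chi S_a\chi]\,da-\int(vf_c'')'\,\chi S_{vt}\chi\,dv .
\end{align*}
The last two operators are uniformly bounded, and
\begin{equation}\label{eq:Dgap}
(\bD\Phi_c)\pi_{J_ct}\simeq0,\qquad(\bD Y_c)\pi_{J_ct}\simeq0 .
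\end{equation}
For $\Phi_c$ this is \eqref{eq:supp}. For the first term of $\bD Y_c$, we use $[H,\chi S_a\chi]\approx_a0$ and Lemma~\ref{lem:sum}. For the second, we use that $(vf_c'')'$ has integral zero, while $S_{vt}\pi_{J_ct}$ does not depend on $v\in J_c$.

Let $\delta=m\eta/96$. We define $F(x)$ by convolving
$$x\mapsto\max_{|c|\leq c_0}\big(x_c-m\eta c^2/32\big)$$
with a smooth probability density supported in $\{\max_c|x_c|<\delta\}$. The function $F$ is convex and $\sum_c\partial_cF=1$. We say that $c$ is \emph{active} at $x$ if the $c$th term is within $3\delta$ of the maximum. By the choice of $c_0$, the indices $\pm c_0$ are not active near the box $|x_c|\leq|c|\eta E_1$. If another index $c$ is active, comparing it with its two neighbors gives
$$\tfrac4\eta(x_{c+1}+x_{c-1}-2x_c)\leq\tfrac m2 .$$
On the other hand, $\frac4\eta(X_{c+1}+X_{c-1}-2X_c)=\cE[g_c]$, where $g_c\geq0$ everywhere and $g_c\geq1$ for $|v-v_c|\leq\eta/2$. Hence \eqref{eq:gap} implies that
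\begin{equation}\label{eq:active}
q_{J_ct}\,G(X)\,\chi_0\simeq0\qquad\text{if $c$ is active on the support of }G .
\end{equation}

\smallskip\noindent\emph{Monotonicity.}
Let $e_c$ be the $c$th basis vector, and put $F^c=F(\cdot+\delta e_c)$ and $G^c=F^c-F$. The index $c$ is active on the support of $G^c$. If $G$ is one of $F$, $F^c$, $G^c$, then $c'$ is active on the support of $\partial_{c'}G$, and $\sum_{c'}\partial_{c'}G$ is constant. For such $G$ we set
$$D_G=G(X)+\sum_{c'}\partial_{c'}G(X)\,u_{c'} .$$
The chain rule gives $\bD D_G\simeq u\cdot G''(X)u+\sum_{c'}\partial_{c'}G(X)\,\bD\Phi_{c'}$. By \eqref{eq:Dgap} and \eqref{eq:active}, the last sum is negligible when it is multiplied by $\chi_0$ on the left. For the same reason, $(\bD Y_c)D_{G^c}\chi_0\simeq0$. Therefore the bounded self-adjoint operators
$$\Lambda_\pm=\chi_0\,{\rm Re}\big(D_{F^c}+D_F\pm\tfrac12Y_cD_{G^c}\big)\chi_0$$
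satisfy
$$\bD\Lambda_\pm\simeq\chi_0\,u\cdot\Big[(1\pm\tfrac12Y_c)(F^c)''(X)+(1\mp\tfrac12Y_c)F''(X)\Big]u\,\chi_0 .$$
By convexity, the right side is a nonnegative function of almost commuting operators. Thus $\bD\Lambda_\pm\geq-Ct^{-\eps}$. The families $e^{itH}\Lambda_\pm e^{-itH}$ are then bounded and increasing, up to terms which converge in norm. Hence they converge strongly.

Taking the difference, we see that $e^{itH}Y_cD_{G^c}\Xi_t$ converges for all $\Xi$ of energy at most $E$. Since $\sum_{c'}\partial_{c'}G^c=0$, we also have
$$t^{-1}\bD\big(t\,Y_cG^c(X)\big)\chi_0\simeq Y_cD_{G^c}\chi_0 .$$
Passing to Ces\`aro means, we conclude that the first of the limits
$$Z_c\Xi=\lim_{t\to\infty}e^{itH}Y_cG^c(X)\Xi_t,\qquad\Gamma_c\Xi=\lim_{t\to\infty}e^{itH}G^c(X)\Xi_t$$
exists. The second exists by the same argument, with $Y_c$ replaced by $1$. Both commute with every cutoff. By convexity $\sum_cG^c\geq\delta\sum_c\partial_cF=\delta$. Hence $\sum_cG^c(X)\geq\delta-o(1)$ and $\Gamma:=\sum_c\Gamma_c\geq\delta$.

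\smallskip\noindent\emph{Conclusion.}
By \eqref{eq:active} and Lemma~\ref{lem:cut}, $Y_c$ acts asymptotically as $S_{v_ct}$ on $G^c(X)\Xi_t$. Thus $(\Gamma_c\Xi)_t-S_{v_ct}(Z_c\Xi)_t\to0$, and (1) holds with $\Xi_c=Z_c\Gamma^{-1}\Xi$.

Under the assumption of (2), all the vectors $Y_c\Xi_t$ are asymptotic to $S_{vt}\Xi_t$, and also to $\chi S_{vt}\Xi_t$. With $\Xi'=\Gamma^{-1}\sum_cZ_c\Xi$ we obtain $\sum_cG^c(X)(\chi S_{vt}\Xi_t-\Xi'_t)\to0$. The lower bound on $\sum_cG^c(X)$ gives (2).
\end{proof}

\subsection*{Step 4. Scattering states}
On $\cF\ominus\mathbb C\Omega$, let $x_*$ be the position of the point with the largest $s$, and let $\Delta$ be the diameter of the set of all positions. We use $x_*$ as a coordinate, together with translation invariant ones. Then $P=-i\partial_{x_*}$, and $P$ commutes with $\Delta$. In particular, $P$ is absolutely continuous on $\Omega^\perp$.

Let $\psi\in\gh$ have bounded energy and mass $m'$. Then $\psi_t=e^{-it\sqrt{P^2+m'^2}}\psi$ is a free evolution in the variable $x_*$, and the distribution of $\Delta$ does not depend on $t$. If $I$ is an open set containing the velocity support of $\psi$, it follows that $\psi_t-\pi_{(It)^c}\psi_t\to0$ in $L^2$. This convergence holds in every $L^p$ with $p<\infty$, by interpolation. For admissible vectors and disjoint neighborhoods $I_j$ of their velocity supports, we deduce that
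\begin{equation}\label{eq:prod}
\prod_j\psi_{j,t}-\prod_j\pi_{(I_jt)^c}\psi_{j,t}\to0\qquad\text{in }L^2.
\end{equation}
The factors of the second product are independent and have mean zero. The $j$th factor has at least one point, and all its points lie in $I_jt$.

We prove the existence of \eqref{eq:HR} by induction on $n$. By multilinearity we may assume that $I_1<\dots<I_n$ are intervals at positive distance from each other. Let $\Psi=(\psi_1\times\cdots\times\psi_{n-1})_+$, which has bounded energy by induction, and let $v$ lie between $I_{n-1}$ and $I_n$. Proposition~\ref{prop:cluster}(2) applies to $\Xi=\Psi\otimes\psi_n$. By \eqref{eq:prod}, $S_{vt}\Xi_t$ is asymptotic to $(\prod_j\psi_{j,t})\otimes\Omega$. Hence the limit \eqref{eq:HR} exists and has bounded energy.

By \eqref{eq:prod}, its norm is $\prod_j\|\psi_j\|$. To compute the scalar product of two such vectors, we split all the velocity supports along a fine partition of $\R$. This is possible because $P/H$ has no eigenvalue on $\gh$. Independence then gives the scalar product of the Fock space. For the same reason, admissible products are total in the Fock space. Hence $\Omega_+$ is an isometry, and the intertwining relations are immediate from \eqref{eq:HR}. We denote its range by $\out$. This subspace reduces $H$ and $P$, and contains $\Omega$ and $\gh$.

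\subsection*{Step 5. RAGE theorem and Mourre estimate}
We begin with a virial theorem for states which do not break up at a linear rate.

\begin{lemma}\label{lem:virial}
Let $\psi\perp\Omega$ have bounded energy, and assume that
\begin{equation}\label{eq:one}
q_{(-\infty,v_1t)}\,q_{(v_2t,\infty)}\,\psi_t\to0\qquad\text{for all }v_1<v_2 .
\end{equation}
Then
$$\lim_{T\to\infty}\frac1T\int_0^T\langle\psi_t,\cT(1)\psi_t\rangle\,dt=\Big\langle\psi,\frac{P^2}H\psi\Big\rangle .$$
In particular, $\langle\psi,\cT(1)\psi\rangle=\langle\psi,P^2H^{-1}\psi\rangle$ if $\psi\perp\Omega$ is an eigenvector of $M$ of bounded energy.
\end{lemma}

\begin{proof}
The operator $\chi\pi_{(a,\infty)}\chi$ is the compression of $\chi S_a\chi$ to $\gH\otimes\Omega$. By Lemmas~\ref{lem:cut} and~\ref{lem:sum},
$$\int\Big|\frac d{dt}\|q_{(a,\infty)}\psi_t\|^2\Big|\,da\leq C .$$
We average over $RT/4\leq a\leq RT/2$ and argue in the same way on the left. This gives, as $T\to\infty$,
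\begin{equation}\label{eq:tight}
\sup_{0\leq t\leq T}\|q_{\{|x|>RT/2\}}\psi_t\|^2\leq C/R+o(1).
\end{equation}

Let $w\in C_c^\infty(\R;[0,1])$ equal $1$ on $[-R,R]$. Put $f_T(x)=\int_0^{x/T}w$ and $\psi'=(P/H)\psi$. We integrate \eqref{eq:cons} over $[0,T]$. The terms at time $0$ tend to zero, since $f_T\to0$ boundedly. By \eqref{eq:supp} and \eqref{eq:tight} we may replace $w(\cdot/T)$ by $1$, with an error $O(R^{-1/2})+o(1)$. Up to such errors,
\begin{align*}
\langle\psi_T,\cP(f_T)\psi_T\rangle&=\frac1T\int_0^T\langle\psi_t,\cT(1)\psi_t\rangle\,dt,\\
\langle\psi'_T,\cE(f_T)\psi_T\rangle&=\langle\psi',P\psi\rangle .
\end{align*}
It remains to show that the difference of the left sides tends to zero for fixed $R$.

Put $O(f)=\cP(f)-(P/H)\cE(f)$, so that $O(1)=0$. The difference equals $\int w(v)\langle\psi_T,O(1_{>vT})\psi_T\rangle\,dv$, and $O(1_{>vT})=-O(1_{<vT})$. By \eqref{eq:supp}, the configurations lying entirely to the left of $(v-\eps)T$, or entirely to the right of $(v+\eps)T$, contribute $o(1)$. Those with points on both sides contribute $o(1)$ by \eqref{eq:one}. Those with a point within $\eps T$ of $vT$ contribute $O(\eps^{1/2})$ after integration over $v$, by \eqref{eq:qN}. As $\eps$ is arbitrary, the limit follows.

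An eigenvector of $M$ satisfies \eqref{eq:one}, because the distribution of $\Delta$ is constant. Moreover $\langle\psi_t,\cT(1)\psi_t\rangle$ is then constant, since $\cT(1)$ commutes with $P$.
\end{proof}

The next lemma is the RAGE theorem of the model. It says that a state of sharp mass which is not a particle cannot have a bounded diameter.

\begin{lemma}\label{lem:RAGE}
Let $m'>0$ and $L>0$, and let $g_\delta$ be the characteristic function of $\{0<|M-m'|<\delta\}$. Then $\|1(\Delta\leq L)\,g_\delta\,\chi\|\to0$ as $\delta\to0$, for every cutoff $\chi$.
\end{lemma}

\begin{proof}
The operator $\mathcal K=\pi_{\{|x|>L\}}\chi$ is compact, by \eqref{eq:D} and the criterion following \eqref{eq:Poinc}. Since $g_\delta\to0$ strongly, we have $\|\mathcal Kg_\delta\|\to0$.

Let $u=\mathcal K^*G$ with $\|G\|\leq1$, and let $f_R$ be the function $x$ truncated at $\pm R$. By Lemma~\ref{lem:cut}, $u$ and $Hu$ have no points outside $[-L-r,L+r]$, up to $\Or$. By \eqref{eq:Ef}, $\|\tilde\chi\,\cE(f_R)u\|$ is therefore bounded uniformly in $R$ and $G$, for every cutoff $\tilde\chi$.

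On vectors of bounded energy, \eqref{eq:cons} and Lemma~\ref{lem:boost} give
$$[e^{isH+iaP},\cE(f_R)]\to(aH+sP)e^{isH+iaP}$$
weakly as $R\to\infty$, with the bound $C(|s|+|a|)$. Hence, for $k\in C_c^\infty(\R^2)$,
$$i[k(H,P),\cE(f_R)]\to\big((H\partial_P+P\partial_H)k\big)(H,P).$$
We take $k=\beta(P)g(M)\tilde\chi(H)$, where $\tilde\chi=1$ near $\supp\chi$ and $0\leq g\in C_c^\infty(0,\infty)$. Given an interval $J$, we choose $\beta$ smooth with $\beta'\geq1_J$ and $|\beta|\leq|J|$. The vector field $H\partial_P+P\partial_H$ annihilates $g(M)$. We thus find
$$m\langle u,1_J(P)g(M)u\rangle\leq\langle u,H\beta'(P)g(M)u\rangle\leq C|J|\,\|g(M)u\| .$$
Letting $g$ tend to $g_\delta$, we obtain $\|1_J(P)(\mathcal Kg_\delta)^*\|^2\leq C|J|\|\mathcal Kg_\delta\|$.

Kato's theorem \cite{Kato66} states that, for a bounded operator $A$,
$$\int_\R\|Ae^{iaP}\psi\|^2da\leq2\pi\|\psi\|^2\sup_J\frac{\|1_J(P)A^*\|^2}{|J|}.$$
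We apply it to $A=\mathcal Kg_\delta$. Since $\int e^{-iaP}\pi_{\{|x|>L\}}e^{iaP}da\geq L\,1(\Delta\leq L)$ on $\Omega^\perp$, the lemma follows.
\end{proof}

For $p=(p^0,p^1)\neq0$, let $d_\delta(p)$ be the infimum of $\langle\psi,\cT(1)\psi\rangle$ over the unit vectors whose energy-momentum lies in the open ball $B_\delta(p)$. Set $d(p)=\sup_{\delta>0}d_\delta(p)$. This is finite if $p$ is in the spectrum. Moreover, $\liminf d_{\delta_j}(p_j)\geq d(p)$ whenever $p_j\to p$ and $\delta_j\to0$.

\begin{proposition}[Mourre estimate]\label{prop:Mourre}
Every nonzero point $p$ of the joint spectrum is a finite sum of points $p_i$, each on the mass shell of a nonzero eigenvalue of $M$, such that
$$d(p)\geq\sum_i\frac{(p_i^1)^2}{p_i^0}.$$
\end{proposition}

\begin{proof}
We argue by induction on the integer part of $p^0/m$. Take unit vectors $\psi_k$ with energy-momentum in $B_{1/k}(p)$, such that $\langle\psi_k,\cT(1)\psi_k\rangle\to d(p)$. Let $m'$ be the mass of $p$, and put
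$$\tau=\lim_{L\to\infty}\limsup_{k\to\infty}\|1(\Delta>L)\psi_k\|^2 .$$

Suppose first that $\tau=0$, and let $\psi_k'=1(M\neq m')\psi_k$. Then
$$\|\psi'_k\|^2=\langle\psi'_k,\psi_k\rangle\leq\|1(\Delta\leq L)\psi'_k\|+\|1(\Delta>L)\psi_k\| ,$$
so $\psi_k'\to0$ by Lemma~\ref{lem:RAGE}. Hence $m'$ is an eigenvalue, and $d(p)=(p^1)^2/p^0$ by Lemma~\ref{lem:virial}.

Suppose now that $\tau>0$. We cut $\R$ at the positions $a_j=a+jL$, with $a$ uniformly distributed in $[0,L)$. We then exchange each cell with a vacuum copy, independently and with probability $1/2$. Call $S$ the resulting random unitary operator.

Let $A$ be a cutoff, $\chi\cP(1)\chi$ or $\chi\cT(1)\chi$. The commutator $[A,S]$ is a telescoping sum, over the cuts that are used, of the $[A,S_{a_j}]$ multiplied on both sides by exchanges. These exchanges do not alter the $\rho_{a_j}$. Let $G=\psi_k\otimes\Omega$ and $G'=[A,S]G$, for which $\|\cN^{1/2}G'\|\leq C$. Lemma~\ref{lem:sum} gives
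$$\|G'\|^2\leq C\sum_j\rho_{a_j}(G')\rho_{a_j}(G)\leq C\Big(\sum_j\rho_{a_j}(G)^2\Big)^{1/2}.$$
The average of the right side over $a$ is $O(L^{-1/2})$, uniformly in $k$.

We can therefore let $L\to\infty$ and $k\to\infty$ along a sequence for which $\|1(\Delta>L)\psi_k\|^2\geq\tau/2$, and find $\delta\to0$, with the following properties. In mean square, $SG$ is asymptotic to its projection $\Xi$ on the vectors of $\gH\otimes\gH$ with total energy-momentum in $B_\delta(p)$. The average of $\langle\Xi,\cT(1)\Xi\rangle$ tends to $d(p)$. The average weight of $\Xi$ in $\Omega^\perp\otimes\Omega^\perp$ tends to some $\theta\geq\tau/4$. The last property holds because, when $\Delta>L$, the two extreme points end up in different copies with probability $1/2$.

The form $\cT(1)=\cT_1(1)+\cT_2(1)$ does not couple the sectors $\Omega^\perp\otimes\Omega$, $\Omega\otimes\Omega^\perp$ and $\Omega^\perp\otimes\Omega^\perp$. In the first two it is at least $d_\delta(p)$ on our vectors. In the third, let $p_1,p_2$ denote the energy-momenta of the two copies. Since $\cT_1(1)$ commutes with $p_2$, its expectation is at least that of $d_\delta(p-p_2)\geq d_{2\delta}(p_1)$. The same holds with the two copies interchanged. Passing to the limit, we find nonzero points $p_1,p_2$ of the spectrum such that $p_1+p_2=p$ and
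$$d(p)\geq(1-\theta)\,d(p)+\theta\big(d(p_1)+d(p_2)\big).$$
Thus $d(p)\geq d(p_1)+d(p_2)$. Since $p_i^0\leq p^0-m$, the induction hypothesis applies to $p_1$ and $p_2$.
\end{proof}

\subsection*{Step 6. Completeness}
Assume that $\out$ contains all the vectors of energy at most $E-m$, which is true for $E<2m$. Let $\psi\perp\out$ have energy at most $E$. We show that $\psi=0$.

We first prove that $\psi$ satisfies \eqref{eq:one}. Let $Q_t=q_{(-\infty,v_1t)}q_{(v_2t,\infty)}$, and apply Proposition~\ref{prop:cluster}(1) to $\psi\otimes\Omega$ with $I=(v_1,v_2)$. This gives
$$Q_t\psi_t=\sum_cQ_t\langle\Omega|_2\,S_{v_ct}(\Xi_c)_t+o(1).$$
By \eqref{eq:glue}, the components of $\Xi_c$ in which one copy is the vacuum give vectors with no points on one side of $v_ct$. These are annihilated by $Q_t$. In the remaining component both copies have energy at most $E-m$, so it belongs to $\out\otimes\out$.

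Consider $\Psi\otimes\Psi'$, where $\Psi$ and $\Psi'$ are of the form \eqref{eq:HR}, with velocity supports in intervals that avoid $v_1$, $v_2$ and $v_c$. By \eqref{eq:glue} and \eqref{eq:prod}, the vector $Q_t\langle\Omega|_2S_{v_ct}(\Psi_t\otimes\Psi'_t)$ is asymptotic either to zero, or to the product of all the one-particle factors of $\Psi_t$ and $\Psi'_t$. In the latter case these factors are admissible. Such vectors $\Psi\otimes\Psi'$ are total, and all the maps involved are contractions. Consequently there is $\Psi''\in\out$ with $Q_t\psi_t-\Psi''_t\to0$. Hence
$$\|Q_t\psi_t\|^2=\langle\psi_t,Q_t\psi_t\rangle\to\langle\psi,\Psi''\rangle=0,$$
which is \eqref{eq:one}.

Let $\Theta$ be the set of finite sums of eigenvalues of $M$. It is countable. Since $\psi$ is orthogonal to $\gh$ and to $\Omega$, its spectral measure for $M$ has no atoms. If $\psi\neq0$, the support of its joint spectral measure therefore contains a point $p\neq0$ whose mass is not in $\Theta$. In the decomposition of Proposition~\ref{prop:Mourre}, the velocities $p^1_i/p^0_i$ cannot all be equal, for otherwise the masses would add up. The Cauchy--Schwarz inequality is then strict, and
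$$d(p)>(p^1)^2/p^0 .$$
We replace $\psi$ by its spectral projection on a small ball around $p$, which is nonzero and again orthogonal to $\out$. Then $\langle\psi_t,\cT(1)\psi_t\rangle$ exceeds $\langle\psi,P^2H^{-1}\psi\rangle$ by a fixed positive amount, for all $t$. This contradicts Lemma~\ref{lem:virial}. Hence $\psi=0$, and by induction $\out=\gH$. This completes the proof of Theorem~\ref{thm:AC}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
The first claim is immediate. For $n\geq2$ particles of given masses, the total mass is a non-constant real-analytic function of the momenta, so its spectrum is absolutely continuous. This gives the second claim.

Suppose that $m'<2m_*$ is a non-isolated point of the spectrum of $M$, and let $p=(m',0)$. By Lorentz invariance, there are unit vectors $\psi_k\perp\ker(M-m')$ with energy-momentum in $B_{1/k}(p)$. We apply to them the alternative in the proof of Proposition~\ref{prop:Mourre}. If $\tau=0$ then $\psi_k\to0$, which is absurd. If $\tau>0$ then $p$ is the sum of two nonzero points of the spectrum, which contradicts $m'<2m_*$.
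\end{proof}

\begin{remark}\label{rem:HR}
Let us compare \eqref{eq:HR} with the usual construction for an isolated mass shell. One takes a cylinder function $F$ and the almost local operator
$$B=\int k(s,x)\,e^{isH-ixP}Fe^{-isH+ixP}\,ds\,dx ,$$
where $\widehat k\in C_c^\infty$ is chosen so that $B\Omega$ lies on the shell. One then sets $B_t=\int f_t(x)e^{-ixP}Be^{ixP}dx$, where $f_t$ is a smooth Klein--Gordon wave packet, so that $B_t\Omega=\psi_t$. The Haag--Ruelle state is the limit of $e^{itH}B_{1,t}\cdots B_{n,t}\Omega$.

Let $I\Subset I'\Subset I''$ be open intervals containing the velocities of $f_t$. Up to $O(t^{-\infty})$, only $|s|\leq t^\eps$ and positions in $It$ contribute to $B_t$. Let $\Psi$ have bounded energy, polynomially bounded norm, and $\|q_{I''t}\Psi\|=O(t^{-\infty})$. The constants in Lemma~\ref{lem:cut} for the function $e^{is\lambda}\chi(\lambda)$ grow polynomially in $s$, and $F$ is exponentially localized by \eqref{eq:D}. Hence
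$$B_t\Psi\otimes\Omega=S_{I't}(\Psi\otimes\psi_t)+O(t^{-\infty}),$$
and therefore $B_t\Psi=\psi_t\Psi+O(t^{-\infty})$. By induction on $n$, the Haag--Ruelle state is \eqref{eq:HR}.
\end{remark}

\appendix
\section{Proof of Proposition~\ref{prop:noise}}\label{app:noise}

\subsection*{Lattice approximation}
We regard functions on the lattice $\eps\mathbb Z\cap(-L',L')$ as step functions in $L^2(\R)$, and we omit the projection onto these from the notation. Let $\omega=(m^2-\Delta_\eps)^{1/2}$, with Dirichlet conditions, and let
$$\mathcal V(\phi)=\tfrac12\|\omega\phi\|^2+\int_{-L}^L{:}V(\phi){:}\,dx .$$
Denote by $e^{-U}$ the ground state of $-\frac12\Delta_\phi+\mathcal V$. The corresponding Euclidean measure is the law of the stationary solution of
\begin{equation}\label{eq:latSDE}
d\phi_s=-\nabla U(\phi_s)\,ds+dW_s .
\end{equation}

If time is discretized as well, we obtain densities proportional to $\exp(-\frac12\langle\phi,Q\phi\rangle-\sum_zV_z(\phi_z))$. Here $Q>0$ has nonpositive off-diagonal entries, and the $V_z$ are convex. For such measures, the Helffer--Sj\"ostrand representation \cite{HS94,NS97} gives
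\begin{equation}\label{eq:HS}
0\leq\Cov(\phi_z,\phi_{z'})\leq Q^{-1}_{zz'},\qquad|\Cov(F,G)|\leq\sum_{z,z'}Q^{-1}_{zz'}\|\partial_zF\|_\infty\,\bE|\partial_{z'}G| .
\end{equation}
If the $V_z$ are even, then the even moments of linear functionals are at most their Gaussian values \cite[Thm.~5.1]{BL76}. In particular $\bE\,{:}\cosh(\alpha\phi_z){:}\leq1$.

We differentiate with respect to the coupling at $z'$ and use \eqref{eq:HS} together with $|V'|\leq\sqrt{4\pi}\,V$. This shows that switching on the interaction outside a large box changes the expectation of a local Lipschitz function by an exponentially small amount, uniformly in the lattice. For a fixed box the lattice measures converge to the continuum one, since the interaction is nonnegative and converges in $L^2$. We can therefore choose a sequence of parameters $(\eps,L,L')$, labelled by $n$, such that the solutions $\phi^n$ of \eqref{eq:latSDE} converge in law to $\mu$. By the moment bounds, this includes the sharp-time fields.

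\subsection*{Estimates on the lattice}
With a time step $\tau$ and finitely many layers, $U$ is replaced by minus the logarithm of the partition function of the future, given $\phi_0$. Its Hessian is $\tau^{-1}+\frac\tau2\mathcal V''(\phi_0)-\tau^{-2}\Cov(\phi_\tau,\phi_\tau)$. We apply \eqref{eq:HS} and pass to the limit in the sense of distributions. This gives the entrywise inequalities
$$U''_{ij}\geq\omega_{ij}\quad\text{for all }i,j,\qquad U''_{ij}\leq0\quad\text{for }i\neq j .$$
The row sums of $\omega$ are at least $m$, so $U''\geq m$ as a matrix. Hence the spectral gap is at least $m$, and the stationary solution of \eqref{eq:latSDE} is a function of the past noise.

The derivative $w(s)=D_{-s,\cdot}\,\phi_0^n(h)$ solves $\dot w=-U''(\phi^n_{-s})w$ with $w(0)=h$. Let $p^\eps_s$ be the analogue of $p_s$ on $\eps\mathbb Z$, which dominates $e^{-s\omega}$ entrywise. For $h\geq0$, the inequalities on $U''$ imply
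$$0\leq w(s+\delta)\leq p^\eps_\delta*w(s).$$
We now use that $(a-b)^2\leq a^2-b^2$ for $0\leq b\leq a$, once in position space and once in Fourier space. This yields
$$\|p^\eps_\delta*w(s)-w(s+\delta)\|^2+\|w(s)-p^\eps_\delta*w(s)\|^2\leq\|w(s)\|^2-\|w(s+\delta)\|^2 .$$
The integral of the right side over $s>0$ is at most $\delta\|h\|^2$. Thus $w$, extended by zero, has an $L^2$ modulus of continuity $C\delta^{1/2}\|h\|$ in both variables, uniformly in $n$. By linearity, \eqref{eq:D} holds for $\phi_0^n(h)$ and every $h\in L^2$, with $p^\eps_s$ in place of $p_s$.

Next we bound the drift. Let $\Omega_n$ be the normalized ground state and $H_n$ the Hamiltonian minus its lowest eigenvalue. Since $\partial_h\Omega_n\perp\Omega_n$,
\begin{equation}\label{eq:drift}
m\,\bE(\partial_hU)^2\leq\langle\partial_h\Omega_n,H_n\partial_h\Omega_n\rangle=\tfrac12\bE\,\partial_h^2\mathcal V\leq C\|h\|_{H^1}^2 .
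\end{equation}

\subsection*{The limit}
For fixed $h$, the derivatives $D\phi_0^n(h)$ take their values in a compact subset of $L^2(\R^2)$ which is independent of $n$. By the criterion following \eqref{eq:Poinc}, we may pass to a subsequence such that $\phi_0^n(h)\to\phi_0(h)$ in $\cF$ for all $h\in L^2$. We define $\phi_s$ by shifting the noise in time. Then $\phi$ has the law $\mu$. The constraints \eqref{eq:D} are convex and closed, so they hold for $\phi_0(h)$. By the chain rule they hold for all cylinder functions. From \eqref{eq:drift} we get
\begin{equation}\label{eq:Os}
\|\phi_s(h)-\phi_0(h)-W(1_{[0,s]}\otimes h)\|\leq Cs\|h\|_{H^1}.
\end{equation}

We now prove the Markov property. Let $F$ be a cylinder function and $\beta\in C_c(0,\infty)$. The function $\psi_n=\int\beta(s)\bE[F(\phi^n_s)|W_-]\,ds$ depends only on $\phi^n_0$, and it converges to $\psi=\int\beta(s)\bE[F(\phi_s)|W_-]\,ds$. Its gradient is $\int\beta(s)\bE[D_{0,\cdot}F(\phi_s^n)|W_-]\,ds$. In particular $\|\nabla\psi_n\|\leq C$. Let $0<\kappa<1$. By stationarity and the compactness used above, there is a finite rank projection $K$ on $L^2(\R)$, with range in $C_c^\infty$, such that $\bE\|(1-K)\nabla\psi_n\|^2\leq\kappa^2$ for all $n$.

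Let $\xi$ be an independent standard Gaussian vector in the range of $K$. Put $z=K\phi_0^n+\kappa\xi$ and $f_n(z)=\bE[\psi_n|z]$. Given $z$, the field $\phi_0^n$ has a density whose negative logarithm has Hessian at least $2m+\kappa^{-2}K$. The Brascamp--Lieb inequality \cite[Thm.~4.1]{BL76} bounds the variance of a function by the expectation of the inverse Hessian, evaluated on its gradient. Hence
$$\bE\Var(\psi_n|z)\leq C\kappa^2,\qquad\Cov(K\phi_0^n|z)\leq\kappa^2 .$$
Since $\nabla f_n=\kappa^{-2}\Cov(\psi_n,K\phi_0^n|z)$, it follows that $\bE|\nabla f_n|^2\leq C$.

Averaging $f_n$ over $\xi$, we obtain cylinder functions within $C\kappa$ of $\psi_n$. For fixed $\kappa$, all their derivatives are bounded uniformly in $n$. By the Arzel\`a--Ascoli theorem, $\psi$ is within $C\kappa$ of a cylinder function $F_\kappa$ with $\bE\|\nabla F_\kappa\|^2\leq C$. Thus $\psi$ is a function of $\phi_0$. Since $\beta$ is arbitrary, so is $\bE[F(\phi_s)|W_-]$. This is the Markov property, and it proves (1).

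For a cylinder function, \eqref{eq:Os} gives
$$\langle F,HF\rangle=\lim_{s\to0}\frac1{2s}\bE|F(\phi_s)-F(\phi_0)|^2=\frac12\bE\|\nabla F\|^2 .$$
The vectors $\psi$ above span a form core, and each of them is the weak limit of the $F_\kappa$ in the form domain. This proves (3), and (4) follows by closure.

Finally, \eqref{eq:Os} implies $\|(1-e^{-sH})\phi_0(h)\|\leq Cs\|h\|_{H^1}$, which is the bound on $b_h$. The difference of the two sides of \eqref{eq:SDE} is a martingale in $s'$ with increments $O(s'-s)$ in $L^2$. It therefore vanishes, and (2) is proved.\qed

\section{Proof of Lemma~\ref{lem:boost}}\label{app:boost}

Let $F=e^{i\phi_0(h)}$ with a real $h\in C_c^\infty(\R)$. Such functions span a form core. By Proposition~\ref{prop:noise}(3) and the Leibniz rule,
$$\cE(x)F=\Big(i\,b_{xh}+\frac12\int xh^2\Big)F\in\gH .$$
We claim that, for two such functions $F,G$ and for $s>0$,
\begin{equation}\label{eq:rot}
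\langle\cE(x)F,e^{-sH}G\rangle-\langle F,e^{-sH}\cE(x)G\rangle=-is\langle F,Pe^{-sH}G\rangle .
\end{equation}
A translation adds a multiple of $H$ to $\cE(x)$. We may thus assume that both test functions are supported in $x>0$.

For small $\theta>0$, let $F_\theta=Fe^{iY_\theta}$ be the rotated function, where
$$Y_\theta=\int h(x)\big(\phi(x\sin\theta,x\cos\theta)-\phi(0,x)\big)dx .$$
We first show that
\begin{equation}\label{eq:Ftheta}
\bE[F_\theta|W_-]=F-\theta\,\cE(x)F+o(\theta)\qquad\text{in }L^1 .
\end{equation}

In the spectral representation of the two-point function, with energy $\omega$ and momentum $k$, the vector $\phi_0(h)+\bE[Y_\theta|W_-]$ is the function $\int h(x)e^{-x(\omega\sin\theta+ik\cos\theta)}dx$. Its derivative in $\theta$ is bounded by $C_j\,\omega(1+|k|)^{-j}$ for all $j$. For large $j$ this bound is square integrable, by Proposition~\ref{prop:noise}(2). Hence $\bE[Y_\theta|W_-]=-\theta b_{xh}+o(\theta)$ in $L^2$.

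Next, $Y_\theta=(\partial_s\phi)(u_\theta)+O(\theta^2)$ in $L^2$, where
$$u_\theta(s,x)=\frac{h(x/\cos\theta)}{\cos\theta}\,1(0<s<x\tan\theta).$$
Consider the random distribution $\zeta=\partial_s\phi-W$. The Gaussian bound on the covariance of $\phi$ gives $\|\zeta(u)\|\leq2\|u\|_{L^2}$, and \eqref{eq:SDE} gives $\|\zeta(u)\|\leq C\int\|u(s,\cdot)\|_{H^1}ds$. The function $u_\theta(\theta s,x)$ converges in $L^2$ as $\theta\to0$. Approximating its limit by smooth functions, we get $\|\zeta(u_\theta)\|=o(\theta^{1/2})$. Thus $Y_\theta=W(u_\theta)+o(\theta^{1/2})$, where $W(u_\theta)$ is a Gaussian variable independent of $W_-$, with variance $\theta\int xh^2+O(\theta^2)$. Since
$$\big|(e^{iy}-iy)-(e^{iy'}-iy')\big|\leq|y-y'|(|y|+|y'|),$$
we obtain \eqref{eq:Ftheta}.

Rotation invariance of $\mu$ means that
$$\big\langle\bE[F_\theta|W_-],e^{-sH}G\big\rangle=\big\langle F,e^{-s\cos\theta\,H+is\sin\theta\,P}\,\bE[G_\theta|W_-]\big\rangle .$$
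We differentiate at $\theta=0$. The errors in \eqref{eq:Ftheta} are paired with bounded functions, and we obtain \eqref{eq:rot}.

By analytic continuation in $s$ and Fourier transformation, \eqref{eq:rot} implies that, for $g\in C_c^\infty(\R)$ and $u=g(H)G$,
\begin{equation}\label{eq:rot2}
\langle F,\cE(x)u\rangle=\big\langle F,\,g(H)\cE(x)G+iPg'(H)G\big\rangle .
\end{equation}
By \eqref{eq:D}, \eqref{eq:Poinc} and Lemma~\ref{lem:cut}, we have $\|q_{\{|x|>r\}}u\|=\Or$. Formula \eqref{eq:Ef}, applied to $\min(x^2,R)$, then shows that $\bE\int x^2|\nabla_xu|^2dx<\infty$. Hence \eqref{eq:rot2} extends to all $F$ in the form domain.

Let $\psi$ have bounded energy. We use \eqref{eq:rot2} with $F=\psi$ and the function $\lambda g(\lambda)$, then with $F=H\psi$ and the function $g$, and subtract. This gives $\langle\psi,i[H,\cE(x)]u\rangle=\langle\psi,Pu\rangle$. The left side is the limit of $\langle\psi,i[H,\cE(f_R)]u\rangle=\langle\psi,\cP(1_{[-R,R]})u\rangle$, where $f_R$ is $x$ truncated at $\pm R$. It therefore equals $\langle\psi,\cP(1)u\rangle$. The vectors $u$ approximate every vector of bounded energy, with a common bound on the energy, and the lemma follows.\qed

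\begin{thebibliography}{99}\small
\bibitem{AHK74} S.~Albeverio and R.~H{\o}egh-Krohn, The Wightman axioms and the mass gap for strong interactions of exponential type in two-dimensional space-time, \emph{J. Funct. Anal.} 16 (1974), 39--82.
\bibitem{AHK77} S.~Albeverio and R.~H{\o}egh-Krohn, Dirichlet forms and diffusion processes on rigged Hilbert spaces, \emph{Z. Wahrsch. Verw. Gebiete} 40 (1977), 1--57.
\bibitem{AG73} W.~O. Amrein and V.~Georgescu, On the characterization of bound states and scattering states in quantum mechanics, \emph{Helv. Phys. Acta} 46 (1973), 635--658.
\bibitem{Ara60} H.~Araki, Hamiltonian formalism and the canonical commutation relations in quantum field theory, \emph{J. Math. Phys.} 1 (1960), 492--504.
\bibitem{BL76} H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, \emph{J. Funct. Anal.} 22 (1976), 366--389.
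\bibitem{CD82} M.~Combescure and F.~Dunlop, Three-body asymptotic completeness for $P(\phi)_2$ models, \emph{Comm. Math. Phys.} 85 (1982), 381--418.
\bibitem{DL83} C.~D'Antoni and R.~Longo, Interpolation by type I factors and the flip automorphism, \emph{J. Funct. Anal.} 51 (1983), 361--371.
\bibitem{DMN92} G.~Da Prato, P.~Malliavin and D.~Nualart, Compact families of Wiener functionals, \emph{C. R. Acad. Sci. Paris} 315 (1992), 1287--1291.
\bibitem{DS77} P.~Deift and B.~Simon, A time-dependent approach to the completeness of multiparticle quantum systems, \emph{Comm. Pure Appl. Math.} 30 (1977), 573--583.
\bibitem{Der93} J.~Derezi\'nski, Asymptotic completeness of long-range $N$-body quantum systems, \emph{Ann. of Math.} 138 (1993), 427--476.
\bibitem{Der98} J.~Derezi\'nski, Asymptotic completeness in quantum field theory. A class of Galilei-covariant models, \emph{Rev. Math. Phys.} 10 (1998), 191--233.
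\bibitem{DG00} J.~Derezi\'nski and C.~G\'erard, Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians, \emph{Comm. Math. Phys.} 213 (2000), 39--125.
\bibitem{DGK15} W.~De Roeck, M.~Griesemer and A.~Kupiainen, Asymptotic completeness for the massless spin-boson model, \emph{Adv. Math.} 268 (2015), 62--84.
\bibitem{DyG14} W.~Dybalski and C.~G\'erard, A criterion for asymptotic completeness in local relativistic QFT, \emph{Comm. Math. Phys.} 332 (2014), 1167--1202.
\bibitem{Enss78} V.~Enss, Asymptotic completeness for quantum mechanical potential scattering I, \emph{Comm. Math. Phys.} 61 (1978), 285--291.
\bibitem{FH82} R.~Froese and I.~Herbst, A new proof of the Mourre estimate, \emph{Duke Math. J.} 49 (1982), 1075--1085.
\bibitem{FP77} J.~Fr\"ohlich and Y.~M. Park, Remarks on exponential interactions and the quantum sine-Gordon equation in two space-time dimensions, \emph{Helv. Phys. Acta} 50 (1977), 315--329.
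\bibitem{Gie83} R.~Gielerak, Verification of the global Markov property in some class of strongly coupled exponential interactions, \emph{J. Math. Phys.} 24 (1983), 347--355.
\bibitem{Graf90} G.~M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, \emph{Comm. Math. Phys.} 132 (1990), 73--101.
\bibitem{Gro75} L.~Gross, Logarithmic Sobolev inequalities, \emph{Amer. J. Math.} 97 (1975), 1061--1083.
\bibitem{Haag58} R.~Haag, Quantum field theories with composite particles and asymptotic conditions, \emph{Phys. Rev.} 112 (1958), 669--673.
\bibitem{HS65} R.~Haag and J.~A. Swieca, When does a quantum field theory describe particles?, \emph{Comm. Math. Phys.} 1 (1965), 308--320.
\bibitem{HS94} B.~Helffer and J.~Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} 74 (1994), 349--409.
\bibitem{JW06} A.~Jaffe and E.~Witten, Quantum Yang--Mills theory, in \emph{The Millennium Prize Problems}, Clay Math. Inst., 2006, 129--152.
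\bibitem{Kato66} T.~Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966), 258--279.
\bibitem{LL15} J.~Lampart and M.~Lewin, A many-body RAGE theorem, \emph{Comm. Math. Phys.} 340 (2015), 1171--1186.
\bibitem{Lec08} G.~Lechner, Construction of quantum field theories with factorizing S-matrices, \emph{Comm. Math. Phys.} 277 (2008), 821--860.
\bibitem{Lew11} M.~Lewin, Geometric methods for nonlinear many-body quantum systems, \emph{J. Funct. Anal.} 260 (2011), 3535--3595.
\bibitem{LZ88} T.~Lyons and W.~Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988), 249--271.
\bibitem{NS97} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997), 55--84.
\bibitem{Rue62} D.~Ruelle, On the asymptotic condition in quantum field theory, \emph{Helv. Phys. Acta} 35 (1962), 147--163.
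\bibitem{Rue69} D.~Ruelle, A remark on bound states in potential-scattering theory, \emph{Nuovo Cimento A} 61 (1969), 655--662.
\bibitem{SS87} I.~M. Sigal and A.~Soffer, The $N$-particle scattering problem: asymptotic completeness for short-range systems, \emph{Ann. of Math.} 126 (1987), 35--108.
\bibitem{Sim74} B.~Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.
\bibitem{SZ76} T.~Spencer and F.~Zirilli, Scattering states and bound states in $\lambda P(\phi)_2$, \emph{Comm. Math. Phys.} 49 (1976), 1--16.
\bibitem{Yaf93} D.~Yafaev, Radiation conditions and scattering theory for $N$-particle Hamiltonians, \emph{Comm. Math. Phys.} 154 (1993), 523--554.
\bibitem{Zeg84} B.~Zegarli\'nski, Uniqueness and the global Markov property for Euclidean fields: the case of general exponential interaction, \emph{Comm. Math. Phys.} 96 (1984), 195--221.
\end{thebibliography}

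\end{document}
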